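\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}{Remark}

\def\bbq{\mathbb{Q}}
\def\bbr{\mathbb{R}}
\def\bbc{\mathbb{C}}
\def\cO{\mathcal{O}}
\def\fb{\mathfrak{b}}
\def\Nm{\operatorname{N}}
\def\id{\mathrm{id}}
\def\dimF{\dim_{\mathrm{F}}}

\title{Self-similar sets of Pisot--Salem type have Fourier dimension zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a symmetric Cantor set whose ratio is the reciprocal of a Salem number has Fourier dimension zero, and so does the Cantor set with the two ratios $1/2$ and $1/3$, although both are sets of multiplicity. No measure on these sets has Fourier decay faster than a fixed power of the logarithm. The underlying estimate also bounds the Fourier dimension of self-similar sets with arbitrary algebraic parameters in terms of the heights of their ratios.
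\end{abstract}

\section{Introduction}

For $\theta>2$ consider the symmetric Cantor set
$$C_\theta:=\Bigl\{\sum_{j\geq1}\varepsilon_j\theta^{-j}\,:\,\varepsilon_j\in\{0,1\}\Bigr\}\,,$$
and let $C_{2,3}$ be the attractor of the maps $x\mapsto x/2$ and $x\mapsto(x+2)/3$. Throughout, a \emph{measure} is a Borel probability measure on $\bbr$, and $\widehat\nu(\xi):=\int e^{2\pi i\xi x}\,d\nu(x)$. The \emph{Fourier dimension} $\dimF E$ of a Borel set $E$ is the supremum of those $a\in[0,1]$ for which some measure with $\nu(E)=1$ satisfies $|\widehat\nu(\xi)|^2=O(|\xi|^{-a})$.

By theorems of Salem \cite{salem} and of Salem and Zygmund \cite{SZ}, the set $C_\theta$ carries a measure with $\widehat\nu(\xi)\to0$ exactly when $\theta$ is not a Pisot number. Li and Sahlsten \cite{LS} showed that $C_{2,3}$ carries such a measure as well. These sets are therefore sets of multiplicity for trigonometric series, and the question arises whether they also have positive Fourier dimension. We answer it in the negative in both settings.

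\begin{thm}\label{thm:main}
If $\theta>2$ is a Salem number, then $\dimF C_\theta=0$. Also, $\dimF C_{2,3}=0$.
\end{thm}

Positive Fourier dimension is the typical behaviour. It holds for $C_\theta$ outside a set of $\theta$ of Hausdorff dimension zero, by Erd\H{o}s \cite{erdos} and Kahane \cite{kahane}, and Solomyak \cite{solomyak} extended this to unequal ratios. It also holds for attractors of analytic systems that contain a non-affine map, unless the attractor is a point; see \cite{BB1}. Deciding which self-similar measures have power decay is a well-known open problem \cite{varju}.

The closest negative results concern particular measures. Kahane \cite{kahane} observed that the natural measure on $C_\theta$ has no power decay when $\theta$ is a Salem number; see also \cite[Section 5]{PSS} and \cite{MS}. Baker and Banaji \cite{BB2} constructed self-similar measures whose transforms tend to zero arbitrarily slowly. They also report on work of Paukkonen, Sahlsten and Streck, who found self-similar measures with incommensurable ratios that decay only logarithmically. Such results do not determine the Fourier dimension of the support, because another measure on the same set could behave better. Theorem \ref{thm:main} excludes all measures at once. To our knowledge, these are the first self-similar sets of multiplicity with algebraic parameters that are shown to have Fourier dimension zero.

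Both parts of Theorem \ref{thm:main} are instances of one arithmetic condition, which is the subject of the next subsection. The standard facts that we need are collected in Section \ref{sec:prelim}.

\subsection{Systems of Pisot--Salem type}

Let $F\subset\bbr$ be a number field of degree $d$. The letter $\sigma$ denotes an embedding of $F$ into $\bbc$, and $\id$ is the inclusion. Let $K$ be the attractor of the maps
\begin{equation}\label{eq:system}
f_i(x):=\frac{x}{\theta_i}+t_i\,,\qquad \theta_i,t_i\in F\,,\quad |\theta_i|>1\,,\quad 1\leq i\leq m\,,
\end{equation}
and let $s$ be its Hausdorff dimension. No separation condition is imposed.

\begin{defn}\label{def:ps}
The system \eqref{eq:system} is of \emph{Pisot--Salem type} if every $\theta_i$ is an algebraic integer and $|\sigma(\theta_i)|\leq1$ for all $i$ and all $\sigma\neq\id$. For such a system:
\begin{enumerate}
\item $r$ is the rank of the multiplicative group generated by $|\theta_1|,\ldots,|\theta_m|$;
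\item $\ell$ is the number of embeddings $\sigma$ such that $|\sigma(\theta_i)|=1$ for some $i$.
\end{enumerate}
\end{defn}

In other words, each $|\theta_i|$ is a Pisot or a Salem number that generates $F$. Integers greater than $1$ count as Pisot numbers, so every system with integer $\theta_i$ and rational $t_i$ is of this type. Theorem \ref{thm:main} follows from a quantitative statement, in which the measure need not be supported on $K$.

\begin{thm}\label{thm:log}
Suppose that \eqref{eq:system} is of Pisot--Salem type and that $s<1$. If a measure $\nu$ satisfies $\widehat\nu(\xi)=O\bigl((\log|\xi|)^{-A}\bigr)$ as $|\xi|\to\infty$, where
\begin{equation}\label{eq:A}
A>\frac{r-1+\ell s/2}{1-s}\,,
\end{equation}
then $\nu(K)=0$. In particular, $\dimF K=0$.
\end{thm}

For example, $C_{2,3}$ has $r=2$, $\ell=0$ and $s=0.787\ldots$, so no measure on it satisfies $\widehat\nu(\xi)=O\bigl((\log|\xi|)^{-5}\bigr)$.

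\begin{remark}
A power of the logarithm is the correct scale in Theorem \ref{thm:log}. Indeed, $\log2/\log3$ is not a Liouville number, and hence by \cite{LS} the set $C_{2,3}$ does carry a measure with $\widehat\nu(\xi)=O\bigl((\log|\xi|)^{-A}\bigr)$ for some $A>0$. We make no claim that the exponent in \eqref{eq:A} is optimal.
\end{remark}

Kaufman \cite{kaufman} proved that the numbers with bounded partial quotients form a set of positive Fourier dimension. The piecewise linear counterpart of the continued fraction is the L\"uroth series
$$x=\frac1{a_1}+\frac1{a_1(a_1-1)a_2}+\frac1{a_1(a_1-1)a_2(a_2-1)a_3}+\cdots\,,\qquad a_j\geq2\,,$$
and for it Kaufman's theorem fails.

\begin{corol}\label{cor:luroth}
The set of numbers with bounded L\"uroth digits $a_j$ has Fourier dimension zero.
\end{corol}

The proof of Theorem \ref{thm:log} estimates the mass of the union of all cylinders that have a given contraction ratio. This estimate is available for every system with algebraic parameters. Let $\cO$ be the ring of integers of $F$. For $\theta\in F$ put $\fb(\theta):=\{\gamma\in\cO:\gamma\theta\in\cO\}$ and
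$$H(\theta):=\Nm(\fb(\theta))\prod_\sigma\max\{1,|\sigma(\theta)|\}\,,$$
where $\Nm$ is the norm of an ideal. If $\theta$ generates $F$, this is its Mahler measure. The number
$$\kappa:=\max_{1\leq i\leq m}\frac{\log H(\theta_i)}{\log|\theta_i|}-1$$
is non-negative, and it vanishes precisely for systems of Pisot--Salem type.

\begin{thm}\label{thm:height}
For every system \eqref{eq:system} with $s<1$,
\begin{equation}\label{eq:height}
\dimF K\leq\frac{\kappa}{\kappa+1-s}\,s\,.
\end{equation}
\end{thm}

For instance, $C_{5/2}$ has $\kappa=s=0.756\ldots$, and \eqref{eq:height} gives $\dimF C_{5/2}\leq s^2<0.573$. Finally, once the ratios are of Pisot--Salem type, vanishing of the Fourier dimension is generic in the translations, in the sense of Baire.

\begin{thm}\label{thm:generic}
Let $\theta_1,\ldots,\theta_m$ be as in Definition \ref{def:ps}, with $\sum_i|\theta_i|^{-1}<1$. Then the set of $(t_1,\ldots,t_m)\in\bbr^m$ for which the attractor of the maps $x\mapsto x/\theta_i+t_i$ has Fourier dimension zero is a dense $G_\delta$ set.
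\end{thm}

\begin{remark}
We do not prove a converse to Theorem \ref{thm:log}, so the classification of self-similar sets of positive Fourier dimension remains incomplete. We expect that $\dimF C_\theta>0$ for every algebraic $\theta>2$ that is neither a Pisot nor a Salem number, but we cannot show this even for $\theta=5/2$. For transcendental $\theta$, see Remark \ref{rem:salem}.
\end{remark}

\section{Basic properties of self-similar sets and number fields}\label{sec:prelim}

We write $\|x\|$ for the distance from $x$ to the nearest integer. Whenever $s<1$, the letter $s'$ denotes a number with $s<s'<1$. Constants implied by $\ll$ may depend on $F$, on the system \eqref{eq:system} and on $s'$. In Sections \ref{sec:log} and \ref{sec:power} they may also depend on the measure and on the exponents chosen there.

If all the $t_i$ are multiplied by a positive integer, then $K$ is dilated by the same factor. This affects neither the hypotheses nor the conclusions of Theorems \ref{thm:log} and \ref{thm:height}. In their proofs we may therefore assume that $t_i\in\cO$ for all $i$.

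For a word $w=w_1\ldots w_N$ over $\{1,\ldots,m\}$ put $f_w:=f_{w_1}\circ\cdots\circ f_{w_N}$. Then
\begin{equation}\label{eq:word}
f_w(x)=\frac{u_w+x}{\theta_w}\,,\qquad \theta_w:=\theta_{w_1}\cdots\theta_{w_N}\,,\qquad u_w:=\sum_{j=1}^Nt_{w_j}\theta_{w_j}\theta_{w_{j+1}}\cdots\theta_{w_N}\,.
\end{equation}
Consequently, if all the words of a finite set $W$ have the same product $\theta_w=\Theta$, then
\begin{equation}\label{eq:union}
\bigcup_{w\in W}f_w(K)=\frac{D+K}{\Theta}\,,\qquad\text{where } D=\{u_w:w\in W\}\subset F\,.
\end{equation}

The box dimension of a self-similar set equals its Hausdorff dimension, with or without overlaps \cite{falconer}. Hence, for $X\geq1$,
\begin{equation}\label{eq:box}
K\text{ can be covered by }O(X^{s'})\text{ intervals of length }\frac1{12X}\,.
\end{equation}

Embed $F$ in $\bbr^{d_1}\times\bbc^{d_2}\cong\bbr^d$ by means of its real embeddings and one embedding from each complex conjugate pair. A nonzero ideal $\fb\subseteq\cO$ becomes a lattice of covolume $c_F\Nm(\fb)$, where $c_F$ depends only on $F$. Every nonzero $\gamma\in\fb$ satisfies
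\begin{equation}\label{eq:norm}
\prod_\sigma|\sigma(\gamma)|\geq\Nm(\fb)\,,
\end{equation}
and the trace $\sum_\sigma\sigma(\gamma)$ of any $\gamma\in\cO$ is a rational integer. We shall also use Blichfeldt's principle: if a measurable set has volume at least $M$ times the covolume of a lattice, then some translate of it contains at least $M$ lattice points. This is seen by averaging over the translates.

For a finite non-empty set $D\subset F$ define
$$\fb(D):=\{\gamma\in\cO:\gamma D\subset\cO\}\,,\qquad \rho_\sigma(D):=\max\Bigl\{1,\max_{u\in D}|\sigma(u)|\Bigr\}\,,$$
and
\begin{equation}\label{eq:Q}
Q(D):=\Nm(\fb(D))\prod_{\sigma\neq\id}\rho_\sigma(D)\geq1\,.
\end{equation}
Neither the cardinality of $D$ nor the size of its elements as real numbers enters this definition. Note that
\begin{equation}\label{eq:kappa}
Q(\{\theta_i\})=\frac{H(\theta_i)}{|\theta_i|}\leq|\theta_i|^\kappa\,.
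\end{equation}

\section{Unions of cylinders and their masses}\label{sec:key}

In this section we bound the mass of a set of the form \eqref{eq:union}. The plan is to find many frequencies that can hardly distinguish between the elements of $D$. For these frequencies the whole union, which may consist of exponentially many cylinders, looks like a single copy of $K$.

Multipliers with small conjugates are a classical tool for Salem numbers, and a single such multiplier underlies Kahane's observation (see \cite[Section 5]{PSS}). We need a large family of them.

\begin{lem}\label{lem:mult}
There is a constant $C_F\geq1$ with the following property. For every finite non-empty $D\subset F$, every real $Q\geq Q(D)$ and every integer $M\geq1$, there are real numbers $\gamma_1<\cdots<\gamma_M$ such that:
\begin{enumerate}
\item\label{item:gap} $\gamma_{j+1}-\gamma_j\geq Q$ for $1\leq j<M$;
\item\label{item:diam} $\gamma_M-\gamma_1\leq C_FMQ$;
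\item\label{item:int} $\|(\gamma_j-\gamma_k)u\|\leq1/24$ for all $j,k$ and all $u\in D$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume first that $Q=Q(D)$, and abbreviate $\fb=\fb(D)$ and $\rho_\sigma=\rho_\sigma(D)$. Consider the body in $\bbr^{d_1}\times\bbc^{d_2}$ given by
$$|x_{\id}|\leq\frac X2\,,\qquad |x_\sigma|\leq\frac1{48d\rho_\sigma}\quad(\sigma\neq\id)\,.$$
Complex conjugate embeddings have the same $\rho_\sigma$, so the volume of this body is $c_F'X\prod_{\sigma\neq\id}\rho_\sigma^{-1}$, where $c_F'>0$ depends only on $F$. Take $X=(c_F/c_F')MQ$. By \eqref{eq:Q} the volume is then $M$ times the covolume of $\fb$. Thus some translate of the body contains $M$ elements $\gamma_1<\cdots<\gamma_M$ of $\fb$. A difference $\gamma$ of two distinct ones is a nonzero element of $\fb$ with
\begin{equation}\label{eq:small}
|\gamma|\leq X\,,\qquad |\sigma(\gamma)|\leq\frac1{24d\rho_\sigma}\quad(\sigma\neq\id)\,.
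\end{equation}
The first inequality gives part \ref{item:diam}. The second, together with \eqref{eq:norm}, gives
$$|\gamma|\geq\Nm(\fb)\prod_{\sigma\neq\id}\rho_\sigma=Q\,,$$
which is part \ref{item:gap}. If $u\in D$, then $\gamma u\in\cO$, so the trace of $\gamma u$ is an integer. By \eqref{eq:small},
$$\|\gamma u\|\leq\sum_{\sigma\neq\id}|\sigma(\gamma)|\,|\sigma(u)|\leq\frac1{24}\,,$$
which is part \ref{item:int}.

For general $Q\geq Q(D)$ put $h=\lceil Q/Q(D)\rceil$, so that $Q\leq hQ(D)\leq2Q$. Apply the case just proved with $hM$ in place of $M$, and keep every $h$th number. The three properties hold with $C_F=\max\{1,2c_F/c_F'\}$.
\end{proof}

For a measure $\nu$ and $T>0$ put
$$\Psi(T):=\sup_{|\xi|\geq T}|\widehat\nu(\xi)|\,.$$
The next lemma is the main estimate behind Theorems \ref{thm:log} and \ref{thm:height}. Its proof uses a non-negative kernel of Fej\'er type, as in the Cassels--Montgomery lower bounds for exponential sums \cite{montgomery}.

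\begin{lem}\label{lem:mass}
Suppose that $s<1$. For every measure $\nu$, every finite non-empty $D\subset F$, all real $\Theta\neq0$ and $Q\geq Q(D)$, and every integer $M\geq1$,
\begin{equation}\label{eq:mass}
\nu\Bigl(\frac{D+K}{\Theta}\Bigr)^2\ll\frac{(MQ)^{s'}}{M}\Bigl(1+\sum_{k=1}^M\Psi(kQ|\Theta|)^2\Bigr)\,.
\end{equation}
\end{lem}

\begin{proof}
Take $\gamma_1,\ldots,\gamma_M$ from Lemma \ref{lem:mult} and define
$$\Phi(y):=\Bigl|\frac1M\sum_{j=1}^Me^{2\pi i\gamma_j\Theta y}\Bigr|^2=\frac1{M^2}\sum_{j,k=1}^M\cos\bigl(2\pi(\gamma_j-\gamma_k)\Theta y\bigr)\,.$$
We estimate
$$I:=\iint\Phi(x-x')\,d\nu(x)\,d\nu(x')=\frac1{M^2}\sum_{j,k=1}^M\bigl|\widehat\nu\bigl((\gamma_j-\gamma_k)\Theta\bigr)\bigr|^2$$
from both sides. By part \ref{item:gap} of Lemma \ref{lem:mult} we have $|\gamma_j-\gamma_k|\geq|j-k|Q$, and so
\begin{equation}\label{eq:upper}
I\leq\frac1M\Bigl(1+2\sum_{k=1}^M\Psi(kQ|\Theta|)^2\Bigr)\,.
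\end{equation}

For the lower bound put $X=C_FMQ$. By \eqref{eq:box}, the set $K$ is covered by intervals $U_1,\ldots,U_J$ of length $1/(12X)$, where $J\ll(MQ)^{s'}$. Partition $E:=(D+K)/\Theta$ into Borel sets $E_1,\ldots,E_J$ with $E_p\subseteq(D+U_p)/\Theta$. If $x,x'\in E_p$, then
$$\Theta(x-x')=u-u'+y\,,\qquad u,u'\in D\,,\quad |y|\leq\frac1{12X}\,.$$
Parts \ref{item:diam} and \ref{item:int} of Lemma \ref{lem:mult} show that, for all $j$ and $k$,
$$\|(\gamma_j-\gamma_k)\Theta(x-x')\|\leq\frac1{24}+\frac1{24}+\frac1{12}=\frac16\,.$$
Therefore $\Phi(x-x')\geq\cos(\pi/3)=1/2$ on $E_p\times E_p$. Since $\Phi\geq0$ everywhere, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:lower}
I\geq\frac12\sum_{p=1}^J\nu(E_p)^2\geq\frac{\nu(E)^2}{2J}\,.
\end{equation}
The inequalities \eqref{eq:upper} and \eqref{eq:lower} give \eqref{eq:mass}.
\end{proof}

\section{Logarithmic decay}\label{sec:log}

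Here we apply Lemma \ref{lem:mass} to a system of Pisot--Salem type. For $T\geq3$ let $W_T$ be the set of words $w$ such that $|\theta_w|\geq T$, while $|\theta_v|<T$ for every proper prefix $v$ of $w$. Every infinite word has a prefix in $W_T$, so
\begin{equation}\label{eq:stopping}
K=\bigcup_{w\in W_T}f_w(K)\,.
\end{equation}
The words in $W_T$ have length $O(\log T)$ and satisfy $T\leq|\theta_w|<T\max_i|\theta_i|$.

\begin{lem}\label{lem:count}
The product $\theta_w$ takes $O\bigl((\log T)^{r-1}\bigr)$ values as $w$ ranges over $W_T$.
\end{lem}

\begin{proof}
The group generated by the $|\theta_i|$ is free abelian of rank $r$. Let $g_1,\ldots,g_r$ be a basis. For $w\in W_T$ we have $|\theta_w|=g_1^{k_1}\cdots g_r^{k_r}$ with integers $k_j=O(\log T)$. Moreover, $\sum_jk_j\log g_j$ lies in a fixed interval of length $\max_i\log|\theta_i|$. As $\log g_r\neq0$, each choice of $k_1,\ldots,k_{r-1}$ leaves $O(1)$ possibilities for $k_r$. The sign of $\theta_w$ contributes a factor of at most $2$.
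\end{proof}

\begin{lem}\label{lem:size}
Every non-empty set $D\subseteq\{u_w:w\in W_T\}$ satisfies $Q(D)\ll(\log T)^\ell$.
\end{lem}

\begin{proof}
All the $\theta_i$ and $t_i$ lie in $\cO$, so $\fb(D)=\cO$. Let $\sigma\neq\id$ and put $\lambda=\max_i|\sigma(\theta_i)|\leq1$. If $w\in W_T$ has length $N$, then \eqref{eq:word} gives
$$|\sigma(u_w)|\ll\lambda+\lambda^2+\cdots+\lambda^N\,.$$
This is $O(1)$ when $\lambda<1$, and $O(\log T)$ for each of the $\ell$ embeddings with $\lambda=1$. The claim follows from \eqref{eq:Q}.
\end{proof}

We can now prove Theorem \ref{thm:log} and its consequences.

\begin{proof}[Proof of Theorem \ref{thm:log}]
By \eqref{eq:A} we have $A>0$, and we may choose $s'\in(s,1)$ such that
$$\eta:=(1-s')A-(r-1)-\ell s'/2>0\,.$$
Let $T$ be large and put $L=\log T$, so that $\Psi(T)\ll L^{-A}$. Group the words in \eqref{eq:stopping} according to the value of $\theta_w$. By \eqref{eq:union} and Lemma \ref{lem:count}, this expresses $K$ as a union of $O(L^{r-1})$ sets $E=(D+K)/\Theta$ with $|\Theta|\geq T$. By Lemma \ref{lem:size}, each of them has $Q(D)\ll L^\ell$.

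Apply Lemma \ref{lem:mass} with $Q=Q(D)$ and $M=\lceil L^{2A}\rceil$. The sum in \eqref{eq:mass} is at most $M\Psi(T)^2\ll1$. Hence
$$\nu(E)^2\ll M^{s'-1}Q^{s'}\ll L^{-2(1-s')A+\ell s'}\,.$$
Taking square roots and summing over the sets $E$, we obtain $\nu(K)\ll L^{-\eta}$. Letting $T\to\infty$ gives $\nu(K)=0$. A measure with power decay satisfies the hypothesis for every $A$, so $\dimF K=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $C_\theta$ is the attractor of $x\mapsto x/\theta$ and $x\mapsto(x+1)/\theta$. If $\theta>2$ is a Salem number, this system is of Pisot--Salem type over $F=\bbq(\theta)$, and $s=\log2/\log\theta<1$. The system that defines $C_{2,3}$ is of Pisot--Salem type over $F=\bbq$, and $s<1$ because $1/2+1/3<1$. Theorem \ref{thm:log} applies to both.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:luroth}]
For $B\geq3$, the numbers whose digits are at most $B$ lie in the attractor $K_B$ of the maps
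$$x\mapsto\frac{x}{a(a-1)}+\frac1a\,,\qquad 2\leq a\leq B\,.$$
This system is of Pisot--Salem type over $\bbq$. Its contraction ratios add up to $1-1/B$, so $K_B$ has dimension less than $1$. By Theorem \ref{thm:log}, a measure with power decay vanishes on every $K_B$, and hence on their union.
\end{proof}

\section{Power decay}\label{sec:power}

For a general system \eqref{eq:system} the quantity $Q(D)$ may be as large as a power of $|\Theta|$. The \emph{type} of a word is the vector $n=(n_1,\ldots,n_m)$, where $n_i$ counts the occurrences of the letter $i$. All words of type $n$ have the same product $\Theta_n=\prod_i\theta_i^{n_i}$. Let $D_n$ be the set of the numbers $u_w$ for $w$ of type $n$.

\begin{lem}\label{lem:type}
There is a constant $C\geq1$ such that
$$Q(D_n)\leq CN^{d-1}|\Theta_n|^\kappa$$
whenever $n_1+\cdots+n_m=N\geq1$.
\end{lem}

\begin{proof}
By \eqref{eq:word}, an element of $D_n$ is a sum of $N$ terms of the form $t_j\prod_i\theta_i^{k_i}$ with $0\leq k_i\leq n_i$. The ideal $\prod_i\fb(\theta_i)^{n_i}$ multiplies each such term into $\cO$, so it is contained in $\fb(D_n)$. Therefore
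$$\Nm(\fb(D_n))\leq\prod_i\Nm(\fb(\theta_i))^{n_i}\,.$$
The same description gives $\rho_\sigma(D_n)\ll N\prod_i\max\{1,|\sigma(\theta_i)|\}^{n_i}$ for each of the $d-1$ embeddings $\sigma\neq\id$. Multiplying these bounds, we get
$$Q(D_n)\ll N^{d-1}\prod_iQ(\{\theta_i\})^{n_i}\,,$$
and \eqref{eq:kappa} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Let
$$\frac{\kappa s}{\kappa+1-s}<a<1\,,$$
and let $\nu$ be a measure with $|\widehat\nu(\xi)|^2=O(|\xi|^{-a})$. It suffices to show that $\nu(K)=0$.

We claim that there are $s'\in(s,1)$ and $b>0$ with
\begin{equation}\label{eq:exponents}
(b+\kappa)s'<b\qquad\text{and}\qquad(b+\kappa)s'<a(b+\kappa+1)\,.
\end{equation}
Choose $s'$ so close to $s$ that $\kappa s'<a(\kappa+1-s')$. At $b=\kappa s'/(1-s')$ we have $b+\kappa=\kappa/(1-s')$, so the second inequality holds there. It still holds when $b$ is increased slightly, and then the first holds as well. This proves the claim.

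Fix a type $n$ of length $N$ and put $R=|\Theta_n|$. By Lemma \ref{lem:type}, we may apply Lemma \ref{lem:mass} with
$$Q=CN^{d-1}R^\kappa\qquad\text{and}\qquad M=\lceil R^b\rceil\,.$$
Since $a<1$,
$$\sum_{k=1}^M\Psi(kQR)^2\ll M^{1-a}(QR)^{-a}\,.$$
By \eqref{eq:exponents} there is therefore an $\eta>0$, independent of $n$, such that
$$\nu\Bigl(\frac{D_n+K}{\Theta_n}\Bigr)^2\ll(MQ)^{s'}\Bigl(\frac1M+\frac1{(MQR)^a}\Bigr)\ll N^{d-1}R^{-2\eta}\,.$$
There are at most $(N+1)^m$ types of length $N$, and by \eqref{eq:union} the corresponding sets cover $K$. For each of them $R\geq\tau^N$, where $\tau=\min_i|\theta_i|>1$. Thus
$$\nu(K)\ll N^{m+d}\tau^{-\eta N}\,,$$
and the right-hand side tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

For $t=(t_1,\ldots,t_m)\in\bbr^m$ let $K_t$ be the attractor of the maps $x\mapsto x/\theta_i+t_i$. For an integer $k\geq1$, let $P_k$ be the set of those $t$ for which $K_t$ carries a measure $\nu$ with
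\begin{equation}\label{eq:closed}
|\widehat\nu(\xi)|\leq k|\xi|^{-1/k}\qquad\text{for all }\xi\neq0\,.
\end{equation}

\begin{lem}\label{lem:closed}
Each set $P_k$ is closed.
\end{lem}

\begin{proof}
Suppose that $t^{(j)}\to t$ and that $\nu_j$ is a measure on $K_{t^{(j)}}$ satisfying \eqref{eq:closed}. The attractors $K_{t^{(j)}}$ converge to $K_t$ in the Hausdorff metric. Hence a subsequence of the $\nu_j$ converges weakly to a measure $\nu$ on $K_t$. Along this subsequence the Fourier transforms converge pointwise, so $\nu$ satisfies \eqref{eq:closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The set of $t$ with $\dimF K_t=0$ is the complement of $\bigcup_kP_k$, so by Lemma \ref{lem:closed} it is a $G_\delta$ set. The assumption $\sum_i|\theta_i|^{-1}<1$ implies that every $K_t$ has dimension less than $1$. By Theorem \ref{thm:log}, our set therefore contains $F^m$, which is dense in $\bbr^m$.
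\end{proof}

\begin{remark}\label{rem:salem}
The proof of Lemma \ref{lem:closed} also shows that $\{\theta>2:\dimF C_\theta=0\}$ is a $G_\delta$ set. Powers of Salem numbers are Salem numbers. So if Salem numbers accumulated at $1$, they would be dense in $(2,\infty)$, and by Theorem \ref{thm:main} this $G_\delta$ set would contain transcendental numbers. A proof that $\dimF C_\theta>0$ for every transcendental $\theta>2$ would thus show that Salem numbers are bounded away from $1$. For a related observation about Bernoulli convolutions, see \cite[Section 5]{PSS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BB1} S.~Baker and A.~Banaji, \emph{Polynomial Fourier decay for fractal measures and their pushforwards}, arXiv:2401.01241.

\bibitem{BB2} S.~Baker and A.~Banaji, \emph{Self-similar and self-conformal measures with slow Fourier decay}, arXiv:2602.05593.

\bibitem{erdos} P.~Erd\H{o}s, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940), 180--186.

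\bibitem{falconer} K.~J.~Falconer, \emph{Dimensions and measures of quasi self-similar sets}, Proc. Amer. Math. Soc. 106 (1989), 543--554.

\bibitem{kahane} J.-P.~Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France 25 (1971), 119--122.

\bibitem{kaufman} R.~Kaufman, \emph{Continued fractions and Fourier transforms}, Mathematika 27 (1980), 262--267.

\bibitem{LS} J.~Li and T.~Sahlsten, \emph{Trigonometric series and self-similar sets}, J. Eur. Math. Soc. 24 (2022), 341--368.

\bibitem{MS} J.~Marshall-Maldonado and B.~Solomyak, \emph{Quantitative weak mixing for typical Salem substitution suspension flows}, arXiv:2601.15035.

\bibitem{montgomery} H.~L.~Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series in Mathematics 84, Amer. Math. Soc., 1994.

\bibitem{PSS} Y.~Peres, W.~Schlag and B.~Solomyak, \emph{Sixty years of Bernoulli convolutions}, in: Fractal geometry and stochastics II, Progr. Probab. 46, Birkh\"auser, 2000, 39--65.

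\bibitem{salem} R.~Salem, \emph{Sets of uniqueness and sets of multiplicity}, Trans. Amer. Math. Soc. 54 (1943), 218--228.

\bibitem{SZ} R.~Salem and A.~Zygmund, \emph{Sur un th\'eor\`eme de Piatetski-Shapiro}, C. R. Acad. Sci. Paris 240 (1955), 2040--2042.

\bibitem{solomyak} B.~Solomyak, \emph{Fourier decay for self-similar measures}, Proc. Amer. Math. Soc. 149 (2021), 3277--3291.

\bibitem{varju} P.~P.~Varj\'u, \emph{Self-similar sets and measures on the line}, arXiv:2109.10629.

\end{thebibliography}

\end{document}
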